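# Exact Distance Oracles for Sparse Directed Graphs in Truly Subquadratic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every δ > 0 there is an ε > 0 such that every directed graph with n vertices, O(n) edges and nonnegative weights has an exact distance oracle with O(n^{2−ε}) space and O(n^δ) query time. For example, space Õ(n^{1.999}) suffices for query time Õ(n^{0.161}). To our knowledge, truly subquadratic space with truly sublinear query time was not known even for reachability, or for exact distances in unweighted undirected graphs. The result answers a folklore question recorded by Pătraşcu and refutes the Directed Reachability Hypothesis. The proof uses the method of Bibbens, Borevitz and McCauley: truncate a large tree structure, and recover the discarded part by function inversion.

## 1. Introduction

### 1.1 The problem and previous results

There are two obvious ways to answer reachability or distance queries in a graph with O(n) edges. One can store all n² answers, or store the graph and search it in Õ(n) time. Can both bounds be beaten at once by a polynomial factor?

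Pătraşcu [Păt11] recorded the reachability version: "preprocess a sparse directed graph in less than n² space, such that reachability queries […] are answered efficiently. The problem seems to belong to folklore, and we are not aware of any nontrivial positive results."

The best previous results that we know of are as follows. Here S denotes space and T denotes query time.

- **Paths of constant length.** For reachability within h edges, Goldstein, Kopelowitz, Lewenstein and Porat [GKLP17] obtained S·T^{2/(h−1)} = O(n²) and conjectured that this is tight. See [ZDK23] for improvements at constant h. For unbounded h their tradeoff collapses to the two obvious solutions. The assertion that nothing better exists is the *Directed Reachability Hypothesis*.
- **Unweighted undirected graphs.** Distance labelings give exact oracles with O(n² log log n / log n) bits [ADKP16, GKU16]. Kosowski, Uznański and Viennot [KUV19] proved that hub labelings, the underlying technique, need total size n²/2^{O(√log n)}. They noted that intermediate tradeoffs for general exact oracles were open.
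- **Approximate distances.** In undirected graphs, truly subquadratic space and sublinear query time are possible with stretch close to 1 [PR13, AG13, BCC+24]. These results give neither exact distances nor directed reachability.
- **Lower bounds.** With w-bit words, T = Ω(log n / log(Sw/n)) [Păt11]. A set-disjointness conjecture implies that *constant* query time needs nearly quadratic space [PR14].

The recent data structure of Alman and Vassilevska Williams [AV26] treats set disjointness over a small universe, which is a special case of paths with two edges. We do not use it.

### 1.2 New results

We work on a word RAM in which a weight or a distance occupies O(1) words. Logarithms are base 2. The notation Õ hides a fixed power of the logarithm of the input size.

**Theorem 1.** Let G be a directed graph with n vertices, m edges and nonnegative weights, and let N = n + m. For every integer k with 2 ≤ k ≤ log N, there is an exact distance oracle for G with

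- space Õ(N^{2−1/k}),
- worst-case query time N^{(31+13⌈log k⌉)/k} · (log N)^{O(log k)}, and
- expected preprocessing time Õ(N^{2+2/k}).

Queries are deterministic and always correct.

The query exponent tends to 0 as k grows. For m = O(n) we obtain, for example:

| Space | Query time |
|---|---|
| O(n^{1.993}) | O(n^{0.954}) |
| Õ(n^{1.999}) | Õ(n^{0.161}) |
| O(n^{2−ε}), for small fixed ε > 0 | n^{O(ε log(1/ε))} |
| O(n²/log^c n), for any fixed c | (log n)^{O(log log n)} |

The first row (k = 128) already refutes the Directed Reachability Hypothesis. Together with [KUV19], the theorem also gives a polynomial separation between the size of hub labelings and the size of oracles with query time n^δ.

A short additional argument covers all densities.

**Theorem 2.** For every c > 0 there is an ε > 0 such that every directed graph with nonnegative weights and n ≤ m ≤ n^{2−c} has an exact distance oracle with space O(n^{2−ε}) and query time O(m^{1−ε}).

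Some bound on m is necessary, since reachability in a bipartite directed graph can encode Ω(m) arbitrary bits.

### 1.3 Method

Bibbens, Borevitz and McCauley [BBM26] shrink a text index by cutting off its bottom subtrees. They recover the contents of a discarded subtree by inverting a function with small preimages. Function inversion goes back to Hellman [Hel80] and Fiat and Naor [FN00]. Earlier data structure applications include [GGH+20, KP19, ACDI24].

We apply this method to the n shortest-path trees of a graph. The obstacle is that inversion needs a function that is cheap to evaluate. For shortest-path trees, the natural functions are as hard as the distance query itself. We overcome this in two stages.

1. For a set X of about n/σ *landmarks*, we build an oracle for the shortest route that passes through X (Section 4). We can afford to store the landmarks' shortest-path trees, and we give each tree a hierarchy of depth k. Optimal routes are then assembled from overlapping partial routes in O(log k) rounds. In each round, inversion both finds the overlapping pieces and eliminates inferior combinations.
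2. For random X, this oracle prunes Dijkstra's algorithm so strongly that we can usually generate a small superset of the needed part of a discarded subtree. One more inversion finds the subtree containing the query target (Section 5).

## 2. Preliminaries

**Normalizing the graph.** Add a directed cycle through all vertices, each of whose edges has weight B, where B exceeds the total original weight. Finite distances are unchanged. Formerly unreachable pairs are exactly those now at distance at least B.

Next, replace each vertex by a zero-weight directed cycle with one node for each incident edge endpoint. This preserves distances. The resulting graph is strongly connected, has 2N vertices, and has all in-degrees and out-degrees at most 2.

In Sections 2–5, V denotes the vertex set of this graph, n = |V|, and d is its distance function. We fix a total order on V. Shortest paths need not be unique.

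Put σ = ⌈n^{1/k}⌉. If k < 10, Dijkstra's algorithm already proves Theorem 1. We may therefore assume that k ≥ 10 and that n is large enough for 16σ⁹ ≤ n². Fixed powers of k are absorbed in Õ.

**Partitioning trees.** A *cluster* is a connected set of vertices of a rooted tree. Its *root* is its vertex closest to the tree's root. The following lemma is standard; compare [Fre85].

**Lemma 3.** For any integer c ≥ 1, a rooted tree with t vertices and at most two children per vertex can be partitioned in linear time into at most 2t/c + 1 clusters, each of size at most c.

*Proof.* Let h = ⌈c/2⌉. Process the vertices bottom-up, and cut off the remaining subtree at a vertex whenever it has at least h vertices. Such a subtree has at most 1 + 2(h−1) ≤ c vertices. At most t/h subtrees are cut off, and fewer than h vertices remain at the end. ∎

## 3. The inversion lemma

The next lemma is a variant of [BBM26, Theorem 5]. Our functions can have large preimages, but only a few *marked* elements of each preimage will matter. We include a proof, which uses a new hash function at each step of a chain, as in rainbow tables [Oec03].

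**Lemma 4.** Let K, λ ≥ 1 be integers, and let max(n, 16Kλ³) ≤ M ≤ n^{O(1)}. Let f map [M] to O(log n)-bit strings or to ⊥, and suppose f can be evaluated deterministically in time E ≥ 1. Suppose some indices are marked, with at most K marked indices in f⁻¹(y) for each y ≠ ⊥. For y ≠ ⊥, define

- L(y) = f⁻¹(y), if |f⁻¹(y)| ≤ Kλ;
- L(y) = the set of marked indices in f⁻¹(y), otherwise.

There is a structure of Õ(M/λ) words that, given y, outputs L(y) in increasing order in worst-case time Õ(Kλ³E). It can be built from a table of f and the marks in expected time Õ(M).

In particular, L(y) is a subset of f⁻¹(y), has at most Kλ elements, and contains every marked preimage of y.

*Proof.* Put Δ = Kλ. Call y ≠ ⊥ *heavy* if it has more than Δ preimages. There are at most M/Δ heavy values. Store them, with their marked preimages, in a sorted table of O(M/λ) words.

Enlarge M by a factor of at most 2 so that it is prime, and set f = ⊥ on the new indices. Define F(x) = (0, f(x)) if f(x) is neither heavy nor ⊥, and F(x) = (1, x) otherwise. Every value of F has at most Δ preimages, and F can be evaluated in time E + O(log n).

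Identify [M] with the field 𝔽_M, and encode the possible values of F injectively as vectors of constant length over this field. For random α and β, the map g(v) = ⟨α, v⟩ + β has uniform, pairwise independent values. It occupies O(1) words.

*One table.* Choose independent maps g₁, …, g_λ of this form. Let q = ⌊M/(8Δλ)⌋, so that q ≥ M/(16Δλ). Create q chains. Each starts at an independent uniform x₀ and continues by

x_i = g_i(F(x_{i−1})), for i = 1, …, λ.

Discard every chain that shares its endpoint x_λ with another chain. Store the pairs (x_λ, x₀) of the remaining chains in sorted order, together with the maps g_i. The table *covers* x if x occurs at a position i < λ of a remaining chain.

We claim that each fixed x is covered with probability at least 1/(32Δ). For a chain C and a position i < λ, let 𝓔(C, i) be the event that all of the following hold:

1. C has x at position i.
2. No other position of any chain holds x.
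3. At no position 0, …, λ does another chain have the same F-value as C.

These qλ events are disjoint, and each implies that x is covered.

The entries of C are independent and uniform, so condition 1 has probability 1/M. Given condition 1, C contains x elsewhere with probability at most λ/M.

Now consider another chain C′. As long as the F-values of C and C′ differ, their next entries are independent and uniform. We can therefore couple C′ with a uniform sequence that is independent of all of C, so that C′ equals this sequence up to and including the first agreement of F-values. If C′ violates condition 2 or 3, then at some position the uniform sequence either equals x or has the same F-value as C. Given condition 1, this has probability at most

(λ+1)(Δ+1)/M ≤ 4λΔ/M.

By a union bound, given condition 1, the other two conditions fail with probability at most 4qλΔ/M ≤ 1/2. Hence x is covered with probability at least qλ/(2M) ≥ 1/(32Δ), as claimed.

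*The structure.* Build ⌈32Δ ln(2M)⌉ independent tables. With probability at least 1/2 they cover every index. Check this, and start again if they do not. The expected time is Õ(M). The space is Õ(Δ(q+λ)) = Õ(M/λ), since M ≥ Kλ³.

*Queries.* If y is heavy, return its stored list. Otherwise, do the following for every table and every i < λ. Put x_{i+1} = g_{i+1}((0, y)) and continue the chain to position λ. If the result is a stored endpoint, rerun the stored chain from its start to position i. Report the entry there if f maps it to y.

Every index is covered, so this reports exactly f⁻¹(y). It uses Õ(Δλ²) evaluations of F. Finally, sort the output and remove duplicates. ∎

In every application below, Kλ³ ≤ σ⁹. We pad the domain to size at least n², so the condition on M holds.

## 4. Shortest routes through landmarks

Fix a nonempty set X ⊆ V of O(n/σ) landmarks, and define

D(a, b) = min_{z∈X} ( d(a, z) + d(z, b) ).

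**Proposition 5.** There is a structure of Õ(n²/σ) words that computes D(a, b) in worst-case time

T_D = σ^{19+13⌈log k⌉} · (log n)^{O(log k)}.

It can be built in expected time Õ(n²σ²).

### 4.1 States

For each z ∈ X, fix a shortest-path tree into z and a shortest-path tree out of z. Both are rooted at z and have at most two children per vertex.

Give each tree a hierarchy of partitions with levels 0, …, k. Level 0 is the whole tree. To obtain level i, apply Lemma 3 with c = σ^{k−i} to every cluster of level i−1. Each cluster then has at most 2σ + 1 ≤ 3σ subclusters at the next level, and the clusters of level k are single vertices. We regard clusters at different levels as different objects.

For each landmark z we store:

- the distances d(v, z) and d(z, v), for all v;
- for both trees, the cluster containing each vertex at each level;
- the root and the list of subclusters of every cluster.

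This takes O(kn|X|) = Õ(n²/σ) words.

A **state** is a triple p = (z, A, B), where z ∈ X, A is a cluster of the in-tree of z, and B is a cluster of its out-tree. Suppose A has level I and root a, and B has level J and root b. We define:

- the **type** of p as (I, J);
- the **key** of p as (I, J, a, b);
- the **cost** of p as the pair (d(a, z) + d(z, b), z), ordered lexicographically.

There are (k+1)²n² possible keys. A state is determined by its key and its landmark.

For 0 ≤ i ≤ I and 0 ≤ j ≤ J, let p[i, j] be the state obtained by replacing A and B with the clusters of levels i and j that contain them. We call p[i, j] an **ancestor** of p, and p a **descendant** of p[i, j]. Every state is its own ancestor. Keys, costs and ancestors can be computed in constant time.

The state p is **winning** if z minimizes (d(a, y) + d(y, b), y) over all y ∈ X.

**Lemma 6.**

(a) Each key has at most one winning state. If one exists, it has strictly smaller cost than every other state with that key.

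(b) Every ancestor of a winning state is winning.

*Proof.* Part (a) holds because different states with the same key have different landmarks.

For (b), let p be winning, with landmark z and roots a, b. Let a′, b′ be the roots of an ancestor. Then a′ lies on the tree path from a to z, and b′ lies on the tree path from z to b. For every y ∈ X,

d(a, y) + d(y, b) ≤ d(a, a′) + [ d(a′, y) + d(y, b′) ] + d(b′, b),

with equality for y = z. Hence a landmark that lexicographically beats z for (a′, b′) would also beat z for (a, b). ∎

In particular, there are only Õ(n²) winning states.

### 4.2 Generators and decoders

Let Y be a set of winning states. We use two kinds of deterministic procedure, each of which always outputs a state or ⊥.

- A **generator** for Y is a procedure e on a domain [M] whose range contains Y.
- A **decoder** for Y is a procedure Q on keys such that Q(key(p)) = p for every p ∈ Y.

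A generator may also output states that are not winning. So may a decoder, on keys that do not belong to states of Y. All time bounds hold for every input.

**Lemma 7.** Let c ∈ {1, 2}. Given a generator for Y with domain size Õ(n²σ^c) and time E, we can build a decoder for Y with time Õ(σ^{3c+3}E), using Õ(n²/σ) additional words.

*Proof.* Let f(x) be the key of e(x), or ⊥ if e(x) = ⊥. For each p ∈ Y, mark one index x with e(x) = p. By Lemma 6(a), each key has at most one marked preimage. Apply Lemma 4 with K = 1 and λ = σ^{c+1}.

Given a key y, evaluate e on every index of L(y) and return the state of least cost. Return ⊥ if the list is empty. All these states have key y. If y = key(p) for some p ∈ Y, then p is among them, and it is returned by Lemma 6(a). ∎

### 4.3 Staircases

Call a winning state **popular** if it has more than σ winning descendants, and **rare** otherwise. Every ancestor of a popular state is popular. Equivalently, every winning descendant of a rare state is rare.

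Each winning state has at most (k+1)² ancestors. Counting ancestor–descendant pairs shows that there are at most (k+1)⁴n²/σ popular states. **We store all popular states** in an array.

A **rim state** is a rare state u, of type (i, j), such that i = 0, or j = 0, or u[i−1, j−1] is popular.

Let p be a winning state of type (I, J). A **staircase of length ℓ** for p is a sequence of rim states

p[i₀, j₀], p[i₁, j₁], …, p[i_ℓ, j_ℓ]

such that j₀ = J, i_ℓ = I, and each step either increases i by one or decreases j by one.

**Lemma 8.** Every rare state has a staircase of length at most 2k.

*Proof.* Let p be rare, of type (I, J). Let i₀ be the least index such that p[i₀, J] is rare. If i₀ and J are both positive, then p[i₀−1, J] is popular, and so is its ancestor p[i₀−1, J−1]. Hence p[i₀, J] is a rim state.

Suppose we have reached a rim state p[i, j] with i < I. There are two cases.

- *j > 0 and p[i, j−1] is rare.* Move to p[i, j−1]. If i = 0 or j = 1, this is a rim state by definition. Otherwise p[i−1, j−1] is popular, because p[i, j] is a rim state. Then p[i−1, j−2] is popular too, so p[i, j−1] is a rim state.
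- *j = 0 or p[i, j−1] is popular.* Move to p[i+1, j]. This state is rare, being a winning descendant of p[i, j]. It is a rim state by the case assumption.

Stop when i = I. This takes at most I + J ≤ 2k steps. ∎

Let Y_r be the set of winning states that have a staircase of length at most 2^r.

**Lemma 9.** There is a decoder for Y₀ with time Õ(σ⁶) and space Õ(n²/σ).

*Proof.* A staircase for p of length at most 1 contains p itself, so every member of Y₀ is a rim state. We give a generator for all rim states.

A rim state with both levels positive is obtained from a stored popular state by choosing one subcluster on each side. There are Õ(n²/σ)·(3σ)² = Õ(n²σ) such choices.

In any other rim state, one of the two clusters is a whole tree. The state is then specified by a landmark, a side, a level and a vertex. There are Õ(n²/σ) such choices.

Each choice can be turned into a state, or into ⊥ if it is invalid, in constant time. Apply Lemma 7 with c = 1. ∎

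### 4.4 Doubling the staircase length

This is the main step. Gluing overlapping optimal pieces is reminiscent of the locally shortest paths of [DI04]. Here the overlap is a rare state, which keeps the number of combinations small.

**Lemma 10.** Given a decoder Q for Y_r with time T, we can build a decoder for Y_{r+1} with time Õ(σ¹³T), using Õ(n²/σ) additional words.

*Proof.*

**Step 1: listing descendants.** For a key y and a type (i, j), define

f(y, i, j) = Q(y)[i, j].

The value is ⊥ if Q(y) = ⊥ or if this ancestor does not exist. The domain has size (k+1)⁴n².

Mark (y, i, j) if y = key(p) for some p ∈ Y_r such that p[i, j] exists and is rare. If a state u has a marked preimage, then u is rare. Moreover, different marked preimages of u come from different winning descendants of u. So each state has at most σ marked preimages.

Apply Lemma 4 with K = λ = σ. The space is Õ(n²/σ). For any state u, let Λ(u) be the list of states Q(y) for (y, i, j) ∈ L(u). This list has three properties:

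1. It has at most σ² entries and can be computed in time Õ(σ⁴T).
2. Every entry is a descendant of u, and so has the same landmark as u.
3. If u is rare, the list contains every descendant of u that belongs to Y_r.

These properties hold however many non-winning states Q outputs.

**Step 2: gluing.** Define a generator e on tuples (y, i, j, ρ), where y is a key, (i, j) is a type, and ρ ∈ [σ²]:

1. Compute p′ = Q(y) = (z, A′, B′) and u = p′[i, j].
2. Let p″ = (z, A″, B″) be entry number ρ of Λ(u).
3. Output (z, A″, B′).

Output ⊥ if any of these objects does not exist. The domain has size Õ(n²σ²), and an evaluation takes time Õ(σ⁴T).

We show that e generates every p ∈ Y_{r+1}. Let p have type (I, J), and let u₀, …, u_ℓ be a staircase for p with ℓ ≤ 2^{r+1}. Put μ = ⌊ℓ/2⌋ and write u = u_μ = p[i, j]. Define

p′ = p[i, J] and p″ = p[I, j].

Both are winning by Lemma 6(b), and both are descendants of u.

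The states u₀, …, u_μ have first level at most i, so they are ancestors of p′ and form a staircase for it. The states u_μ, …, u_ℓ have second level at most j, so they form a staircase for p″. Both staircases have length at most 2^r. Thus p′, p″ ∈ Y_r.

It follows that Q(key(p′)) = p′. Since u is rare, p″ occurs in Λ(u), say at position ρ. Now p″ has the in-tree cluster of p, and p′ has the out-tree cluster of p. Therefore e(key(p′), i, j, ρ) = p.

**Step 3: eliminating inferior combinations.** Apply Lemma 7 to e with c = 2. The resulting decoder takes time Õ(σ⁹·σ⁴T). ∎

The new decoder is again indexed by the Õ(n²) keys. Domain sizes therefore do not grow from one round to the next.

### 4.5 Proof of Proposition 5

Start with Lemma 9, and apply Lemma 10 a total of R = 1 + ⌈log k⌉ times. The total space is Õ(n²/σ). The final decoder takes time σ^{6+13R}(log n)^{O(R)}, which is the claimed T_D. By Lemma 8, it decodes every rare state.

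Given a and b, let z be their lexicographically best landmark. The state (z, {a}, {b}) of type (k, k) is winning. It is its own only descendant, so it is rare. The decoder therefore returns it on the key (k, k, a, b), and we read off D(a, b) = d(a, z) + d(z, b).

It remains to bound the preprocessing time. For each a, run Dijkstra's algorithm from all landmarks at once, giving z the initial label (d(a, z), z) and comparing labels lexicographically. This finds the best landmark for every pair in total time Õ(n²).

From this table we list the winning states and count their winning descendants. We decide membership in Y_r by searching the grid of at most (k+1)² ancestors of each winning state. All this takes time Õ(n²).

During preprocessing we keep full tables of the current decoder and of the lists L(·). The lists are obtained directly from their definition, by sorting the domain by function value. Each function evaluation then costs Õ(1) table lookups. There are O(log k) applications of Lemma 4, each with domain size Õ(n²σ²), so the expected total time is Õ(n²σ²). The full tables are discarded at the end. ∎

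## 5. Exact distances: proof of Theorem 1

### 5.1 Cones

For s, x ∈ V, define the **cone**

C(s, x) = { v ∈ V : d(s, x) + d(x, v) < D(s, v) }.

It consists of the targets for which going from s through x is strictly better than going through any landmark.

**Lemma 11.** Given s, x and d(s, x), we can list C(s, x), together with d(x, v) for each of its vertices v. This takes O(|C(s, x)| + 1) evaluations of D and Õ(|C(s, x)| + 1) additional time.

*Proof.* Suppose v ∈ C(s, x) and u lies on a shortest path from x to v. The triangle inequality gives D(s, v) ≤ D(s, u) + d(u, v). Hence

d(s, x) + d(x, u) = d(s, x) + d(x, v) − d(u, v) < D(s, v) − d(u, v) ≤ D(s, u).

So u ∈ C(s, x) as well.

Run Dijkstra's algorithm from x, keeping labels in a search tree. When a vertex v is extracted with label ℓ, *accept* it if d(s, x) + ℓ < D(s, v). Relax the outgoing edges of accepted vertices only.

Labels are lengths of walks, so every accepted vertex lies in the cone. Conversely, every shortest path from x to a cone vertex stays inside the cone. The usual induction for Dijkstra's algorithm then shows that every cone vertex is extracted with its exact distance and is accepted. Since out-degrees are at most 2, at most 2|C(s, x)| + 1 vertices are extracted. ∎

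The next lemma uses the sampling argument that bounds bunch sizes in [TZ05].

**Lemma 12.** In expected time Õ(n²σ) we can find a nonempty set X with |X| ≤ 3n/σ + 1 and

Σ_{s,x} |C(s, x)| ≤ 3σn².

*Proof.* Sample each vertex independently with probability 1/σ. Let X be the sample together with one fixed vertex.

Fix s and v, and order the vertices x by d(s, x) + d(x, v). If v ∈ C(s, x), then x precedes every sampled vertex. The expected number of such x is at most σ. Summing over s and v, the expected total size of the cones is at most σn².

By Markov's inequality, both required bounds hold with probability at least 1/3. To check them, tabulate D as in Section 4.5 and enumerate the cones using Lemma 11, stopping if their total size exceeds 3σn². Repeat until the check succeeds. ∎

### 5.2 The oracle

Choose X by Lemma 12. Store the graph and the structure of Proposition 5.

**Truncation.** For each source s, take a shortest-path tree out of s. Use Lemma 3 to partition it into O(n/σ) clusters of size at most σ. If x is the root of one of these clusters, call (s, x) an **anchor**, and denote the cluster by P(s, x). Then

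d(s, t) = d(s, x) + d(x, t) for every t ∈ P(s, x).  (1)

Store the O(n²/σ) anchors, with their values d(s, x), in an array.

Call an anchor **wide** if |C(s, x)| > σ³, and **narrow** otherwise, and record which it is. By Lemma 12, there are at most 3n²/σ² wide anchors. For each wide anchor (s, x) and each t ∈ P(s, x), store d(s, t) in a sorted table. This takes O(n²/σ) words. The clusters of narrow anchors are discarded.

**Inversion.** For an anchor (s, x) and ρ ∈ [σ³], define

f(s, x, ρ) = (s, v),

where v is vertex number ρ of C(s, x) in the fixed vertex order. The value is ⊥ if the anchor is wide or if the cone has fewer than ρ vertices. The domain has size O(n²σ²). By Lemma 11, an evaluation takes time Õ(σ³T_D).

Mark (s, x, ρ) if its value is (s, v) with v ∈ P(s, x). For each s the clusters partition V, so each pair (s, v) has at most one marked preimage. Apply Lemma 4 with K = 1 and λ = σ³. This takes Õ(n²/σ) words.

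**Query.** Given (s, t), return the minimum of:

1. D(s, t);
2. the explicitly stored value d(s, t), if there is one;
3. the values d(s, x) + d(x, t) for all (s, x, ρ) ∈ L((s, t)), where d(x, t) is computed by Lemma 11.

**Correctness.** Every candidate is the length of a walk from s to t. It suffices to show that one of them equals d(s, t).

Let (s, x) be the anchor with t ∈ P(s, x). If D(s, t) = d(s, t), the first candidate is exact. If the anchor is wide, the second is exact.

Otherwise the anchor is narrow, and (1) gives

d(s, x) + d(x, t) = d(s, t) < D(s, t).

Thus t ∈ C(s, x), so f(s, x, ρ) = (s, t) for some ρ. This index is marked, so it belongs to L((s, t)). The corresponding candidate is exact by (1).

**Cost.** The total space is Õ(n²/σ). Computing L((s, t)) takes time Õ(σ⁹·σ³T_D). Processing its at most σ³ entries takes time Õ(σ⁶T_D). The query time is therefore

Õ(σ¹²T_D) = σ^{31+13⌈log k⌉} · (log n)^{O(log k)}.

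Using the temporary table of D, we tabulate f and build its inversion structure in expected time Õ(n²σ²).

Finally, n = 2N and σ = Θ(N^{1/k}). The constant factor in σ contributes 2^{O(log k)} to the query time, which is absorbed in (log N)^{O(log k)}. This proves Theorem 1. ∎

## 6. Denser graphs: proof of Theorem 2

Here n and m again refer to the input graph. If m ≤ n^{1.001}, Theorem 1 with k = 128 gives space O(n^{1.995}) and query time O(m^{0.954}).

Otherwise, make the graph strongly connected with a heavy cycle as in Section 2. This at most doubles m. Put τ = (m/n)^{1/3} ≥ n^{1/3000}. We give an oracle with space O(m + n²/τ) and query time Õ(m/τ), which suffices. It is a truncated form of A* search with landmarks [GH05].

Let Z consist of one fixed vertex and a sample that includes each vertex independently with probability τ²/n. Define

π_t(v) = max_{z∈Z} ( d(z, t) − d(z, v) ).

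Then π_t(t) = 0, and π_t(u) ≤ w(u, v) + π_t(v) for every edge (u, v) of weight w(u, v). Consequently, A* search from s extracts vertices in nondecreasing order of their *value* d(s, v) + π_t(v). The value of t is d(s, t).

Let U(s, t) be the set of vertices with value strictly below d(s, t). For fixed v and t, we have v ∈ U(s, t) exactly when

d(s, t) − d(s, v) > d(z, t) − d(z, v) for all z ∈ Z.

As in Lemma 12, the expected number of such s is at most n/τ². Hence the total out-degree of U(s, t), summed over all pairs (s, t), has expectation at most mn²/τ².

By Markov's inequality, we can fix Z with |Z| = O(τ²) such that only O(n²/τ) pairs have a set U(s, t) of total out-degree greater than m/τ. Store the answers for these pairs, the graph, and all distances from Z. Since nτ² = m/τ, the space is O(m + n²/τ).

For any other pair, compute π_t in time O(nτ²) and run A*. Stop as soon as t is extracted or the total out-degree of the extracted vertices exceeds m/τ. Do not scan the edges of the last extracted vertex, and return its value.

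This value is at most d(s, t), since t was not extracted earlier. If it were smaller, all extracted vertices would lie in U(s, t), and neither stopping condition would hold. So the answer is exact, and the time is Õ(m/τ). ∎

## 7. What remains open

We have not optimized the constants. The factor log k in the query exponent comes from the doubling in Section 4.4, and we do not know whether it can be removed. The stronger tradeoff S·T = Õ(n²) asked for in [KUV19] remains open. So does truly subquadratic space with polylogarithmic query time; our results are consistent with the conditional lower bound for constant query time.

## References

- [ACDI24] B. Aronov, J. Cardinal, J. Dallant, J. Iacono. A general technique for searching in implicit sets via function inversion. SOSA 2024. arXiv:2311.12471.
- [ADKP16] S. Alstrup, S. Dahlgaard, M. B. T. Knudsen, E. Porat. Sublinear distance labeling. ESA 2016.
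- [AG13] R. Agarwal, P. B. Godfrey. Distance oracles for stretch less than 2. SODA 2013.
- [AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [BBM26] J. Bibbens, L. Borevitz, S. McCauley. Space-efficient text indexing with mismatches using function inversion. arXiv:2604.01307.
- [BCC+24] D. Bilò, S. Chechik, K. Choudhary, S. Cohen, T. Friedrich, M. Schirneck. Improved distance (sensitivity) oracles with subquadratic space. arXiv:2408.10014.
- [DI04] C. Demetrescu, G. F. Italiano. A new approach to dynamic all pairs shortest paths. J. ACM, 2004.
- [FN00] A. Fiat, M. Naor. Rigorous time/space trade-offs for inverting functions. SIAM J. Comput. 29(3).
- [Fre85] G. N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. SIAM J. Comput., 1985.
- [GGH+20] A. Golovnev, S. Guo, T. Horel, S. Park, V. Vaikuntanathan. Data structures meet cryptography: 3SUM with preprocessing. STOC 2020.
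- [GH05] A. V. Goldberg, C. Harrelson. Computing the shortest path: A* search meets graph theory. SODA 2005.
- [GKLP17] I. Goldstein, T. Kopelowitz, M. Lewenstein, E. Porat. Conditional lower bounds for space/time tradeoffs. WADS 2017. arXiv:1706.05847.
- [GKU16] P. Gawrychowski, A. Kosowski, P. Uznański. Sublinear-space distance labeling using hubs. DISC 2016.
- [Hel80] M. Hellman. A cryptanalytic time-memory trade-off. IEEE Trans. Inf. Theory, 1980.
- [KP19] T. Kopelowitz, E. Porat. The strong 3SUM-INDEXING conjecture is false. Preprint, 2019.
- [KUV19] A. Kosowski, P. Uznański, L. Viennot. Hardness of exact distance queries in sparse graphs through hub labeling. PODC 2019. arXiv:1902.07055.
- [Oec03] P. Oechslin. Making a faster cryptanalytic time-memory trade-off. CRYPTO 2003.
- [Păt11] M. Pătraşcu. Unifying the landscape of cell-probe lower bounds. SIAM J. Comput., 2011. arXiv:1010.3783.
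- [PR13] E. Porat, L. Roditty. Preprocess, set, query! Algorithmica, 2013.
- [PR14] M. Pătraşcu, L. Roditty. Distance oracles beyond the Thorup–Zwick bound. SIAM J. Comput., 2014.
- [TZ05] M. Thorup, U. Zwick. Approximate distance oracles. J. ACM, 2005.
- [ZDK23] H. Zhao, S. Deep, P. Koutris. Space-time tradeoffs for conjunctive queries with access patterns. PODS 2023.
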